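\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\ba}{\mathbf a}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\title[Time regularity for the parabolic $p$-Laplacian]{Regularity in time for the degenerate parabolic $p$-Laplace equation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that weak solutions of $u_t-\Delta_pu=f$, with $p>2$ and $f$ H\"older continuous, have a H\"older continuous time derivative in every dimension. They are therefore $C^{1,\sigma}$ jointly in space and time, and the flux $|\nabla u|^{p-2}\nabla u$ is Lipschitz in space. The proof combines estimates for the linearized equation, an improvement of flatness in time, and the recent sharp gradient estimates for the elliptic problem.
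\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the time derivative of weak solutions of
\begin{align}\label{eq}
u_t-\Delta_pu=f \text{ in } B_1\times(-1,0]\subset\R^n\times\R,
\end{align}
where $p>2$ and $\Delta_pu=\dv(|\nabla u|^{p-2}\nabla u)$. This is the basic model of a diffusion that degenerates where the gradient vanishes. It is used, for instance, for the filtration of non-Newtonian fluids.

E. DiBenedetto and A. Friedman proved in \cite{DF} that the spatial gradient is H\"older continuous; see also \cite{D,IJS,KM}. Less is known about $u_t$. Its square integrability was studied by P. Lindqvist \cite{L} and by A. Cianchi and V. Maz'ya \cite{CM}. More recently S.-C. Lee, Y. Lian, H. Yun and K. Zhang \cite{LLYZ} used Bernstein's method to show that $u_t$ is locally bounded when $f=0$. These works leave open whether $u_t$ is continuous across the critical set $\{\nabla u=0\}$, that is, whether solutions are of class $C^1$. We know of no published answer, even for $f=0$.

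For uniformly parabolic equations, the continuity of $u_t$ follows by applying H\"older estimates to increments in time. H. Chang Lara and G. D\'avila \cite{CD} did so for nonlocal equations, and H. Chang-Lara and D. Kriventsov \cite{CK} treated fully nonlinear equations with a H\"older right hand side. For \eqref{eq} the increments solve a linear equation whose coefficients vanish on the critical set. This set moves with time and may have interior points.

In the elliptic setting, L. Damascelli and B. Sciunzi \cite{DS1,DS2} observed that a source with a strict sign makes negative powers of $|\nabla u|$ integrable. They deduced Sobolev and Harnack inequalities for the linearized operator. A second elliptic ingredient is the optimal $C^{1,1/(p-1)}$ estimate for bounded sources, long known as the $C^{p'}$ conjecture. It was proved in the plane by D. Ara\'ujo, E. Teixeira and J. M. Urbano \cite{ATU1}, and in all dimensions in the recent preprint \cite{Cp}; see also \cite{Cp2}. We quote it as Theorem \ref{sharp}. Its proof in general dimension is computer assisted, while \cite{Cp34} gives a proof without a computer for $n=3,4$.

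Our main result (Theorem \ref{main}) is that for all $n\geq2$, $p>2$ and $\gamma\in(0,1)$ there is $\sigma>0$ such that
\begin{align*}
f\in C^\gamma\quad\Longrightarrow\quad u_t\in C^\sigma_{\rm loc}.
\end{align*}
Nothing is assumed about the sign of $u$ or of $u_t$, or about the critical set. We do not compute $\sigma$, and we do not treat the singular range $p<2$.

The idea is to regard $u_t$ as the source of an elliptic equation. Wherever $u_t$ is away from zero, it forces enough diffusion in the linear equation that $u_t$ itself satisfies. This gives an alternative: either the bound for $|u_t|$ improves at a smaller scale, or $u$ is close to a solution of the form $v(x)+ct$ with $c\neq0$. In the second case the distance to such solutions decays from scale to scale, by a compactness argument in the style of L. Caffarelli \cite{C}. The elliptic theorem keeps the gradient under control along the iteration.

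Section \ref{prelim} fixes the notation and collects the results that we quote. Section \ref{linear} proves a growth estimate for linear equations with a degenerate weight, and Section \ref{nondeg} verifies its hypothesis for the linearized $p$-Laplacian. The improvement of flatness and the alternative are in Section \ref{flat}. Section \ref{final} contains the main theorem and two applications.

\section{Preliminaries}\label{prelim}

We fix $n\geq2$ and $p>2$, and put
\begin{align*}
\beta=\frac1{p-1},\qquad p'=1+\beta.
\end{align*}
A constant is universal if it depends only on $n$ and $p$. For $P=(x,t)$ we write $Q_r(P)=B_r(x)\times(t-r^2,t]$, and $Q_r=Q_r(0)$. H\"older spaces refer to the Euclidean distance $|P-P'|$. The parabolic distance is $d(P,P')=\max(|x-x'|,|t-t'|^{1/2})$.

\subsection{Weak solutions}

A weak solution of \eqref{eq} is a continuous function with $\nabla u\in L^p_{\rm loc}$ that satisfies the equation in distributions. The usual local weak solutions are of this kind when $f$ is bounded, and they obey the comparison principle \cite{D}. We also use the regularized equation
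\begin{align}\label{reg}
u_t=\dv A_\e(\nabla u),\qquad A_\e(\xi)=(\e^2+|\xi|^2)^{\frac{p-2}2}\xi,\qquad 0<\e\leq1.
\end{align}
For every $\e\geq0$,
\begin{align}\label{ell}
(\e^2+|\xi|^2)^{\frac{p-2}2}I\leq DA_\e(\xi)\leq(p-1)(\e^2+|\xi|^2)^{\frac{p-2}2}I.
\end{align}
Suppose that $u$ solves \eqref{eq} or \eqref{reg} in $Q_1$, with $|\nabla u|\leq1$ and $|f|\leq1$. Testing with a bump function of radius comparable to $|t-s|^{1/2}$ gives
\begin{align}\label{half}
|u(x,t)-u(x,s)|\leq C_*|t-s|^{1/2}\text{ in }Q_1,
\end{align}
with $C_*$ universal.

\subsection{Scaling}

For $r,\mu>0$ let
\begin{align*}
T(r,\mu)=r^2\mu^{2-p},\qquad \Theta(r,\mu)=\frac{\mu^{p-1}}r,\qquad u_{r,\mu}(x,t)=\frac{u(rx,Tt)-u(0)}{r\mu}.
\end{align*}
Note that $r\mu=\Theta T$. This operation divides $\nabla u$ by $\mu$ and $u_t$ by $\Theta$. It preserves \eqref{eq}, with right hand side $\Theta^{-1}f(rx,Tt)$, and it preserves \eqref{reg}, with parameter $\e/\mu$. When two scalings are composed, each of $r$, $\mu$, $T$ and $\Theta$ is multiplicative. The choice $\mu=r^\beta$ gives $T=r^{p'}$ and $\Theta=1$.

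\subsection{Previous results}

The first statement is the classical gradient estimate \cite{D,DF,IJS,KM}.

\begin{theorem}[H\"older continuity of the gradient]\label{grad}
There is a universal $\alpha\in(0,1)$ with the following property. Let $0<R'<R$, and let $u$ solve $u_t-\Delta_pu=f$ or \eqref{reg} in $Q_R$, with $\osc u\leq M$ and $|f|\leq M$. Then
\begin{align*}
|\nabla u(P)|\leq C,\qquad|\nabla u(P)-\nabla u(P')|\leq C\,d(P,P')^\alpha\quad\text{for }P,P'\in Q_{R'},
\end{align*}
where $C$ depends only on $n,p,M,R,R'$. Solutions of \eqref{reg} are smooth.
\end{theorem}

Together with \eqref{half}, this shows that a bounded family of solutions has a subsequence that converges locally uniformly, along with the spatial gradients. This is what we mean by compactness. It also applies to $\Delta_pv=g$ with $g$ bounded.

We will use the following standard approximations. If $u_t=\Delta_pu$ in $Q_1$, the solutions $u^\e$ of \eqref{reg} in $Q_{3/4}$ that agree with $u$ on the parabolic boundary are uniformly bounded and converge to $u$ in the above sense. If $v$ is Lipschitz and $\Delta_pv=c$ in a ball, the same holds for the solutions of $\dv A_\e(\nabla v^\e)=c$ with the boundary values of $v$.

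\begin{theorem}[Sharp elliptic estimates]\label{sharp}
There are universal constants $\beta_*\in(\beta,1)$ and $C$ such that:
\begin{enumerate}
\item[(a)] If $\Delta_pv=0$ in $B_1$, then $[\nabla v]_{C^{\beta_*}(B_{1/2})}\leq C\|\nabla v\|_{L^\infty(B_1)}$.
\item[(b)] If $\Delta_pv=g$ in $B_1$, then
\begin{align*}
[\nabla v]_{C^{\beta}(B_{1/2})}\leq C\big(\|\nabla v\|_{L^\infty(B_1)}+\|g\|_{L^\infty(B_1)}^\beta\big).
\end{align*}
\end{enumerate}
\end{theorem}

See \cite{IM,ATU1} for $n=2$, \cite{Cp34} for $n=3,4$, and \cite{Cp,Cp2} for all $n$. That (a) implies (b) was shown in \cite{ATU2}; for the converse see \cite{Gap}.

\subsubsection{Limits of the regularity}

With $k=(p-1)/(p-2)$, the functions
\begin{align*}
k^{-k}(x_1+t)_+^k\qquad\text{and}\qquad nt+|x|^{p'}/p'
\end{align*}
solve \eqref{eq} with $f=0$. The first shows that for $p>3$ the H\"older exponent of $u_t$ cannot exceed $1/(p-2)$. The second shows that the spatial H\"older exponent of $\nabla u$ cannot exceed $\beta$.

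\section{Linear equations with a degenerate weight}\label{linear}

Let $b$ be a measurable function and $\ba$ a measurable matrix on a cylinder, with
\begin{align}\label{structure}
0\leq b\leq\Lambda,\qquad|\ba|\leq\Lambda b.
\end{align}
Since $b$ may vanish, we build the chain rule into the notion of subsolution.

\begin{definition}\label{sub}
A bounded continuous function $z$ with $\nabla z\in L^1_{\rm loc}$ is a subsolution for $(\ba,b)$ if, for every convex nondecreasing $F\in C^2(\R)$,
\begin{align}\label{renorm}
\partial_tF(z)-\dv\big(\ba\nabla F(z)\big)+F''(z)\,b\,|\nabla z|^2\leq0
\end{align}
in the sense of distributions.
\end{definition}

If $\ba\geq bI$, $\nabla z$ is bounded and $z_t\leq\dv(\ba\nabla z)$, then $z$ is a subsolution. To see this, mollify the inequality, multiply it by $F'$ of the mollified function and pass to the limit. By approximation and Fatou's lemma, \eqref{renorm} extends to convex nondecreasing functions $F$ that are $C^2$ except at one point.

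Let $m\geq1$ and $y=z_+^m$. The choice $F(s)=s_+^{2m}$ gives $F''(z)|\nabla z|^2\geq2|\nabla y|^2$. Testing \eqref{renorm} with $\zeta^2$, where $0\leq\zeta\leq1$ vanishes near the parabolic boundary, we obtain
\begin{align}\label{cacc}
\iint b\,\zeta^2|\nabla y|^2\leq C(\Lambda)\iint y^2\big(|\zeta_t|+|\nabla\zeta|^2\big).
\end{align}

In place of a lower bound for $b$ we assume the Morrey condition
\begin{align}\label{morrey}
\iint_{Q_s(P)\cap Q_{3/2}\cap\{z>0\}}\frac1b\leq\Lambda s^{n+2\alpha}\quad\text{for all }P\in Q_{3/2},\ s>0,
\end{align}
with $\alpha$ from Theorem \ref{grad}. It is essential that nothing is required on $\{z\leq0\}$.

\begin{theorem}[Growth estimate]\label{growth}
Let $z\leq1$ be a subsolution in $Q_{3/2}$, and assume \eqref{structure} and \eqref{morrey}. If
\begin{align*}
|\{z\leq0\}\cap Q_1|\geq\nu>0,
\end{align*}
then $z\leq1-\eta$ in $Q_\eta$, where $\eta\in(0,1/2)$ depends only on $n,\alpha,\Lambda,\nu$.
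\end{theorem}

The proof follows Moser \cite{M}. We begin with local boundedness, where integrability is gained from a fundamental solution as in \cite{PP}.

\begin{lemma}\label{sup}
Let $z$ be a subsolution in $Q_{3/2}$, and assume \eqref{structure} and \eqref{morrey}. There are $C$ and $N$, depending only on $n,\alpha,\Lambda$, such that
\begin{align*}
\sup_{Q_r}z_+^2\leq\frac C{(R-r)^N}\iint_{Q_R}z_+^2\quad\text{for }0<r<R\leq3/2.
\end{align*}
\end{lemma}

\begin{proof}
Let $y=z_+^m$ with $m\geq1$. Take a cutoff $\zeta$ for $Q_R$ that equals one on $Q_r$ and satisfies $|\zeta_t|+|\nabla\zeta|^2\leq C(R-r)^{-2}$. All functions are extended by zero outside $Q_R$. In $\R^n\times(-\infty,0)$ we have
\begin{align*}
(\partial_t-\Delta)(\zeta^2y)\leq\dv G+g,
\end{align*}
where
\begin{align*}
G=\zeta^2(\ba-I)\nabla y-y\nabla\zeta^2,\qquad g=y\,\partial_t\zeta^2-\nabla\zeta^2\cdot\ba\nabla y.
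\end{align*}
Let $K_\lambda(P)=d(P,0)^{-\lambda}$ on $\{t>0,\ d(P,0)\leq3\}$ and $K_\lambda=0$ elsewhere. On this set the heat kernel and its gradient are bounded by $CK_{n+1}$. Convolving with the heat kernel, we get
\begin{align*}
y\leq\frac C{(R-r)^2}\,K_{n+1}*\big(\zeta|\nabla y|+y\big)\quad\text{a.e. in }Q_r.
\end{align*}
Summing \eqref{morrey} over dyadic radii shows that $K_{n+\alpha}*(b^{-1}\mathbf 1_{\{z>0\}})\leq C$ in $Q_r$. Moreover $K_{n+\alpha}$ is integrable, and $\nabla y=0$ a.e. on $\{z\leq0\}$. Since $K_{n+1}^2=K_{n+\alpha}K_{n+2-\alpha}$, the Cauchy--Schwarz inequality gives
\begin{align*}
y^2\leq\frac C{(R-r)^4}\,K_{n+2-\alpha}*\big(b\,\zeta^2|\nabla y|^2+y^2\big)\quad\text{a.e. in }Q_r.
\end{align*}
The last kernel belongs to $L^\chi$ for some $\chi=\chi(n,\alpha)>1$. By Young's inequality and \eqref{cacc},
\begin{align*}
\|z_+^{2m}\|_{L^\chi(Q_r)}\leq\frac C{(R-r)^6}\|z_+^{2m}\|_{L^1(Q_R)},
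\end{align*}
with $C$ independent of $m$. We conclude by iterating with $m=\chi^j$ and the radii $r+2^{-j}(R-r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Let $\theta>0$ be small, so that $L=\log(1+1/\theta)\geq2$. Put
\begin{align*}
F(s)=\log\frac{1+\theta}{1+\theta-s_+}\quad(s\leq1),\qquad\psi=F(z).
\end{align*}
Then $0\leq\psi\leq L$ and $F''=(F')^2$ away from the origin. Fix a radially nonincreasing $\zeta\in C_c^\infty(B_{5/4})$ that equals one on $B_1$, and let $\bar\psi(t)$ be the mean of $\psi(\cdot,t)$ with respect to $\zeta^2dx$. From \eqref{renorm} and Young's inequality,
\begin{align}\label{log}
\bar\psi'+c\int b\,\zeta^2|\nabla\psi|^2\,dx\leq C
\end{align}
in distributions. Hence $\int_{-1}^0\int b\,\zeta^2|\nabla\psi|^2\leq CL$.

The $L^1$ Poincar\'e inequality holds for the weight $\zeta^2$, because $\zeta^2(x)\zeta^2(x')\leq\zeta^2$ on the segment from $x$ to $x'$. Combining it with the Cauchy--Schwarz inequality and \eqref{morrey}, we find
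\begin{align}\label{poinc}
\int_{-1}^0\int\zeta^2|\psi-\bar\psi|\leq C\int_{-1}^0\int\zeta^2|\nabla\psi|\leq C\sqrt L.
\end{align}

Define $r$ by $4r^2|B_1|=\nu/2$. The function $\psi$ vanishes on a subset of $B_1\times(-1,-4r^2)$ of measure at least $\nu/2$. By \eqref{poinc}, $\bar\psi(t_1)\leq C\sqrt L/\nu$ for some $t_1\in(-1,-4r^2)$. By \eqref{log}, a bound of the same form holds at all later times. On $\{z>1-\theta\}$ we have $\psi\geq L-\log2\geq L/2$, and so
\begin{align*}
|\{z>1-\theta\}\cap Q_{2r}|\leq\frac C{\nu\sqrt L}.
\end{align*}
The subsolution $(z-1+\theta)/\theta$ is at most one and still satisfies \eqref{morrey}. If $\theta$ is small enough, Lemma \ref{sup} shows that it is at most $1/2$ in $Q_r$. We take $\eta=\min(r,\theta/2)$.
\end{proof}

\section{Nondegeneracy of the linearized equation}\label{nondeg}

For a solution $u$ of \eqref{reg} we write
\begin{align}\label{coef}
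w=(\e^2+|\nabla u|^2)^{1/2},\qquad b=w^{p-2},\qquad\ba=DA_\e(\nabla u).
\end{align}
Every first derivative $z$ of $u$, including $u_t$, solves $z_t=\dv(\ba\nabla z)$. The next lemma is a parabolic counterpart of the integral estimates in \cite{DS1}.

\begin{lemma}\label{weight}
Let $u$ solve \eqref{reg} in $Q_2$ with $\osc u\leq M$. For $P\in Q_{3/2}$ and $s>0$,
\begin{align*}
\iint_{Q_s(P)\cap Q_{3/2}}\frac{u_t^2}b\leq Cs^{n+2\alpha},\qquad\iint_{Q_{3/2}}\frac{u_t^2}{b\,w^{1/2}}\leq C,
\end{align*}
where $C$ depends only on $n,p,M$.
\end{lemma}

\begin{proof}
By Theorem \ref{grad} and \eqref{ell}, condition \eqref{structure} holds in $Q_{7/4}$. Since $u_t=\ba_{ij}u_{ij}$,
\begin{align}\label{trace}
u_t^2/b\leq Cb\,|D^2u|^2.
\end{align}
For $s\leq1/16$ we apply \eqref{cacc}, with $m=1$, to $\pm(u_i-u_i(P))$ in $Q_{2s}(P)$. These functions are bounded by $Cs^\alpha$, so
\begin{align*}
\iint_{Q_s(P)}b\,|D^2u|^2\leq Cs^{n+2\alpha}.
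\end{align*}
This gives the first estimate for small $s$, and for the other radii by covering.

Next let $F(s)=(\e^2+s^2)^{3/4}$. We have $F''(s)\geq\frac34(\e^2+s^2)^{-1/4}$. Thus $F''(u_i)\geq\frac34w^{-1/2}$, and $F(u_i)$ and $F'(u_i)^2/F''(u_i)$ are bounded in $Q_{7/4}$. Testing the equation for $u_i$ with $\zeta^2F'(u_i)$ gives
\begin{align*}
\iint_{Q_{3/2}}w^{-1/2}b\,|\nabla u_i|^2\leq C.
\end{align*}
We sum over $i$ and use \eqref{trace} again.
\end{proof}

As a first consequence we recover the boundedness of $u_t$, which was proved in \cite{LLYZ} by another method.

\begin{corollary}\label{bounded}
In the setting of Lemma \ref{weight}, $|u_t|\leq C(n,p,M)$ in $Q_1$.
\end{corollary}

\begin{proof}
By Lemma \ref{weight}, the functions $z=\pm u_t-1$ satisfy \eqref{morrey} and are bounded in $L^2(Q_{3/2})$. Apply Lemma \ref{sup}.
\end{proof}

\begin{corollary}\label{torsion}
Let $\Delta_pv=c$ in $B_2$, with $c$ constant, $|\nabla v|\leq M$ and $M^{-1}\leq|c|\leq M$. For $P\in Q_{3/2}$ and $s>0$,
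\begin{align*}
\iint_{Q_s(P)\cap Q_{3/2}}|\nabla v|^{2-p}\leq Cs^{n+2\alpha},\qquad\int_{B_{3/2}}|\nabla v|^{\frac32-p}\leq C,
\end{align*}
where $C$ depends only on $n,p,M$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{weight} to $v^\e(x)+ct$, let $\e\to0$ and use Fatou's lemma.
\end{proof}

We now derive a H\"older estimate for equations close to the linearization at such a function $v$. The parameter $\vartheta$ measures the error.

\begin{theorem}[H\"older estimate]\label{holder}
Let $0<R'<R\leq1$, $M\geq1$ and $0\leq\vartheta\leq1$. Let $\Delta_pv=c$ in $B_R$, with $c$ constant, $M^{-1}\leq|c|\leq M$ and $\|\nabla v\|_{C^\beta(B_R)}\leq M$. Suppose that in $Q_R$
\begin{align*}
M^{-1}|\nabla v|^{p-2}\leq b\leq M\big(|\nabla v|^{p-2}+\vartheta\big),\qquad|\ba|\leq Mb,\qquad|z|\leq M,
\end{align*}
and that $z-\vartheta t$ and $-z-\vartheta t$ are subsolutions for $(\ba,b)$. Then
\begin{align*}
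|z(P)-z(P')|\leq C(|P-P'|+\vartheta)^{\sigma_0}\quad\text{for }P,P'\in Q_{R'}.
\end{align*}
Here $\sigma_0\in(0,1)$ depends only on $n,p,M$, and $C$ depends also on $R,R'$.
\end{theorem}

\begin{proof}
Fix $P=(x_0,t_0)\in Q_{R'}$. For $0<r\leq1$ let
\begin{gather*}
\mu_r=|\nabla v(x_0)|+r^\beta,\qquad T_r=r^2\mu_r^{2-p},\\
\cC_r=B_{2r}(x_0)\times(t_0-4T_r,t_0].
\end{gather*}
Then $r^2/C\leq T_r\leq r^{p'}$, and $T_{\lambda r}\leq\lambda^{p'}T_r$ for $\lambda\leq1$. Choose $\bar r\leq1$, depending on $R,R'$, such that $\cC_r\subset Q_R$ for $r\leq\bar r$.

Let $\vartheta\leq r\leq\bar r$, and map $\cC_r$ onto $Q_2$ by translating and dilating. The coefficients $\ba,b$ are multiplied by $\mu_r^{2-p}$. The function $\tilde v(x)=v(x_0+rx)/(r\mu_r)$ satisfies
\begin{align*}
|\nabla\tilde v|\leq1+2M,\qquad\Delta_p\tilde v=c\,r\mu_r^{1-p}\quad\text{in }B_2.
\end{align*}
As $\vartheta\mu_r^{2-p}\leq r^\beta\leq1$, the new weight $\tilde b$ satisfies $M^{-1}|\nabla\tilde v|^{p-2}\leq\tilde b\leq C$.

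If $|\nabla v(x_0)|\geq4Mr^\beta$, then $|\nabla\tilde v|\geq1/4$ in $B_2$. Otherwise $(1+4M)^{1-p}\leq r\mu_r^{1-p}\leq1$, and Corollary \ref{torsion} applies to $\tilde v$. In both cases \eqref{structure} and \eqref{morrey} hold, for any subsolution, with $\Lambda=\Lambda(n,p,M)$.

Let $\omega(r)=\osc_{\cC_r}z$, which we may assume positive, and let $\ell$ be the midpoint of the range of $z$ on $\cC_r$. After replacing $z$ by $-z$ if necessary, $z\leq\ell$ on at least half of the cylinder corresponding to $Q_1$. Theorem \ref{growth}, with $\nu=|Q_1|/2$, applies to the rescaling of
\begin{align*}
\frac2{\omega(r)}\big(z-\ell-\vartheta(t-t_0)-4\vartheta T_r\big).
\end{align*}
For $\lambda=\eta^2/4$ the cylinder $\cC_{\lambda r}$ is mapped into $Q_\eta$. Therefore
\begin{align*}
\omega(\lambda r)\leq(1-\eta/2)\,\omega(r)+4r.
\end{align*}
Iteration gives $\omega(r)\leq Cr^{2\sigma_0}$ for $\vartheta\leq r\leq\bar r$.

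We may assume that $P'$ is not later than $P$. Then $P'\in\cC_r$ for $r=C(|P-P'|+\vartheta)^{1/2}$, provided $r\leq\bar r$, and the estimate follows. If this radius exceeds $\bar r$, we use $|z|\leq M$.
\end{proof}

\section{Flatness in time}\label{flat}

\begin{definition}
A function $u$ is $(c,E)$-flat if
\begin{align*}
|u(x,t)-u(x,0)-ct|\leq E\quad\text{in }Q_1.
\end{align*}
\end{definition}

The following consequence of Theorem \ref{sharp} fixes the constants $\delta$ and $r_0$ for the rest of the paper.

\begin{lemma}\label{decay}
There are universal $\delta,r_0\in(0,1/8]$ with the following property. Let $u_t=\Delta_pu$ in $Q_1$, with $|\nabla u|\leq1$, $|u_t|\leq2\delta$ and $\nabla u(0)=0$. Then, for every $r\leq r_0$,
\begin{align*}
|\nabla u|\leq r^\beta/8\quad\text{in }B_{2r}\times(-8r^{p'},0].
\end{align*}
\end{lemma}

\begin{proof}
Since $\nabla u$ is continuous, $|\Delta_pu(\cdot,t)|\leq2\delta$ for every $t$. Let $v=u(\cdot,0)$ and $s\leq1/2$. If $\delta$ is small depending on $s$, compactness and Theorem \ref{sharp}(a) give $|\nabla v|\leq Cs^{\beta_*}$ in $B_s$, with $C$ universal. By Theorem \ref{sharp}(b) in $B_s$,
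\begin{align*}
[\nabla v]_{C^\beta(B_{s/2})}\leq C\big(s^{\beta_*-\beta}+\delta^\beta\big).
\end{align*}
We choose $s$ and then $\delta$ so that this is at most $1/32$, and set $r_0=s/4$. Then $|\nabla v|\leq r^\beta/16$ in $B_{2r}$.

For $-8r^{p'}<t\leq0$, the function $g=u(\cdot,t)-v$ satisfies $|g|\leq16\delta r^{p'}$. By Theorem \ref{sharp}(b), $[\nabla g]_{C^\beta(B_{1/2})}\leq C$. Taylor's formula with the step $h=\delta^{1/p'}r$ gives
\begin{align*}
|\nabla g|\leq\frac{2\|g\|_\infty}h+Ch^\beta\leq C\delta^{1/p}r^\beta\quad\text{in }B_{2r}.
\end{align*}
This is at most $r^\beta/16$ after decreasing $\delta$.
\end{proof}

\subsection{Improvement of flatness}

\begin{theorem}[Improvement of flatness]\label{improve}
There is a universal $C_1\geq1$ such that, for each $r_1\in(0,1)$, the following holds with some $\rho\in(0,r_1]$ and $\kappa_1\in(0,1)$ depending only on $n,p,r_1$. Let $u$ be a $(c,E)$-flat solution of \eqref{eq} with
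\begin{gather*}
\delta/2\leq|c|\leq2\delta,\qquad0<E\leq\kappa_1,\\
|\nabla u|\leq1,\qquad|\nabla u(0)|\leq\kappa_1,\qquad|f|\leq\kappa_1E.
\end{gather*}
Then $\tilde u=u_{\rho,\rho^\beta}$ satisfies $|\nabla\tilde u|\leq1$ in $Q_1$ and is $(\tilde c,E/2)$-flat, for some $\tilde c$ with $|\tilde c-c|\leq C_1E$.
\end{theorem}

\begin{proof}
The constants $C_1$ and $\rho$ are specified in Steps 3 and 4, independently of the sequence below. If no $\kappa_1$ works, there are counterexamples $u_k,f_k,c_k,E_k$ for $\kappa_1=1/k$, with $u_k(0)=0$. By compactness we may assume that $c_k\to c$ and that $u_k$ converges to a solution of the form $v(x)+ct$, with $\Delta_pv=c$ and $\nabla v(0)=0$.

\emph{Step 1: comparison with an exact solution.} Let $v_k$ solve
\begin{align*}
\Delta_pv_k=c_k\text{ in }B_{7/8},\qquad v_k=u_k(\cdot,0)\text{ on }\partial B_{7/8}.
\end{align*}
Comparison with multiples of $|x|^{p'}$ gives $|v_k|\leq C$. We claim that
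\begin{align}\label{close}
|u_k(\cdot,0)-v_k|\leq CE_k\quad\text{in }B_{7/8}
\end{align}
for large $k$. Define $\lambda>0$ by $\lambda^{p-1}c_k=c_k-3E_k$. Since $|c_k|\geq\delta/2$, we have $|\lambda-1|\leq CE_k$. The function $V=\lambda v_k+(c_k-2E_k)t$ satisfies
\begin{align*}
V_t-\Delta_pV=E_k\geq f_k.
\end{align*}
Let $S$ be the maximum of $u_k(\cdot,0)-\lambda v_k$ on $\overline B_{7/8}$. By flatness, $u_k-V\leq CE_k$ on $\partial B_{7/8}\times[-3/4,0]$, and $u_k-V\leq S-E_k/2$ at $t=-3/4$. The comparison principle gives
\begin{align*}
S\leq\max(CE_k,\,S-E_k/2),
\end{align*}
so $S\leq CE_k$. This is one half of \eqref{close}. The other half follows by considering $-u_k$.

Consequently the functions
\begin{align*}
e_k=\frac{u_k-v_k-c_kt}{E_k}
\end{align*}
are universally bounded in $Q_{7/8}$. By Theorems \ref{grad} and \ref{sharp}(b), $\|\nabla v_k\|_{C^\beta(B_{3/4})}\leq C$, and both $\nabla u_k$ and $\nabla v_k$ converge to $\nabla v$ uniformly in $Q_{3/4}$.

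\emph{Step 2: compactness of $e_k$.} For $\xi,\xi'\in\R^n$ put
\begin{align*}
\ba[\xi,\xi']&=\int_0^1DA_0(s\xi+(1-s)\xi')\,ds,\\
b[\xi,\xi']&=\int_0^1|s\xi+(1-s)\xi'|^{p-2}\,ds.
\end{align*}
These functions are continuous, $bI\leq\ba\leq(p-1)bI$, and $b[\xi,\xi']\geq|\xi'|^{p-2}/C$. We have
\begin{align*}
\partial_te_k-\dv\big(\ba[\nabla u_k,\nabla v_k]\nabla e_k\big)=f_k/E_k,\qquad|f_k/E_k|\leq1/k.
\end{align*}
Hence Theorem \ref{holder} applies to $e_k$ and $v_k$ in $Q_{3/4}$, with a universal $M$ and with $\vartheta=\vartheta_k\to0$. Along a subsequence, $e_k\to e$ uniformly in $Q_{2/3}$, and $\|e\|_{C^{\sigma_0}(Q_{2/3})}\leq C$.

Applying \eqref{cacc} to the positive subsolution $e_k-\vartheta_kt+C$, we get
\begin{align*}
\iint_{Q_{2/3}}|\nabla v_k|^{p-2}|\nabla e_k|^2\leq C.
\end{align*}
By Corollary \ref{torsion} and a covering, $|\nabla v_k|^{2-p}$ is bounded in $L^{q}(B_{2/3})$ for some $q>1$. H\"older's inequality then bounds $\nabla e_k$ in $L^{2q/(q+1)}(Q_{2/3})$. This exponent is greater than one, so $\nabla e_k\rightharpoonup\nabla e$ weakly in that space.

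\emph{Step 3: time regularity of the limit.} For $0<h\leq1/8$ let $D_hg(x,t)=g(x,t)-g(x,t-h)$. Then $D_he_k=(D_hu_k-c_kh)/E_k$. Thus $\pm D_he_k-2t/k$ are subsolutions in $Q_{1/2}$ for the coefficients
\begin{align*}
\ba_k=\ba[\nabla u_k(x,t),\nabla u_k(x,t-h)],\qquad b_k=b[\nabla u_k(x,t),\nabla u_k(x,t-h)].
\end{align*}
These converge uniformly to $DA_0(\nabla v)$ and $|\nabla v|^{p-2}$.

We can pass to the limit in \eqref{renorm}. The first two terms converge. The third, tested with $\varphi\geq0$, is the squared $L^2$ norm of $(F''b_k\varphi)^{1/2}\nabla D_he_k$. This function converges weakly in $L^1$, so its $L^2$ norm is lower semicontinuous. It follows that $\pm D_he$ are subsolutions for $(DA_0(\nabla v),|\nabla v|^{p-2})$. Theorem \ref{holder} with $\vartheta=0$ gives
\begin{align}\label{incr}
\|D_he\|_{C^{\sigma_0}(Q_{R'})}\leq C(R,R')\|D_he\|_{L^\infty(Q_R)},\qquad0<R'<R\leq1/2.
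\end{align}

We now use incremental quotients, as in \cite[Section 5.3]{CC} and, for the time variable, \cite[Section 4]{CD}. Recall \cite[Lemma 5.6]{CC}: if $g$ is bounded on an interval and the quotients $h^{-a}D_hg$ are bounded in $C^{\sigma_0}$, then $g$ is $C^{a+\sigma_0}$ when $a+\sigma_0<1$ and Lipschitz when $a+\sigma_0>1$, with corresponding bounds. We may assume that $1/\sigma_0$ is not an integer. Finitely many applications of this fact and of \eqref{incr}, on shrinking cylinders, give $|D_he|\leq Ch$ in $Q_{1/3}$. One more application of \eqref{incr} bounds $D_he/h$ in $C^{\sigma_0}(Q_{1/4})$. Hence
\begin{align*}
\|e_t\|_{C^{\sigma_0}(Q_{1/4})}\leq C_1
\end{align*}
with $C_1$ universal.

\emph{Step 4: conclusion.} Choose $\rho\leq\min(r_0,r_1,1/16)$ with $2C_1\rho^{\sigma_0}\leq1/4$. Then
\begin{align*}
|e(x,t)-e(x,0)-e_t(0)\,t|\leq\rho^{p'}/4\quad\text{in }B_\rho\times(-\rho^{p'},0].
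\end{align*}
Let $\tilde c_k=c_k+E_ke_t(0)$. By the uniform convergence of $e_k$, the function $(u_k)_{\rho,\rho^\beta}$ is $(\tilde c_k,E_k/2)$-flat for large $k$. Lemma \ref{decay}, applied to $v+ct$, shows that its gradient is at most one in $Q_1$ for large $k$. This contradicts the choice of $u_k$.
\end{proof}

\subsection{The alternative}

Near a critical point, a solution either becomes flat or decays faster than the rate preserved by the scaling with $\Theta=1$.

\begin{theorem}[Decay or flatness]\label{alt}
Given $r_1,E_*\in(0,1)$, there are $\kappa_2\in(0,1)$ and a finite set $\cF$ of pairs $(r,\mu)$, depending only on $n,p,r_1,E_*$, with the following properties. Every pair satisfies
\begin{align}\label{pairs}
r\leq r_1,\qquad T(r,\mu)\leq r_1,\qquad\Theta(r,\mu)\geq1/4.
\end{align}
If $u$ solves \eqref{eq} with $|\nabla u|\leq1$, $|\nabla u(0)|\leq\kappa_2$ and $|f|\leq\kappa_2$, then for some $(r,\mu)\in\cF$ we have $|\nabla u_{r,\mu}|\leq1$ in $Q_1$, and one of the following holds:
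\begin{enumerate}
\item[(i)] $\Theta(r,\mu)\leq1/2$;
\item[(ii)] $u_{r,\mu}$ is $(\delta,E_*)$-flat or $(-\delta,E_*)$-flat.
\end{enumerate}
\end{theorem}

We first perform a single step for the regularized equation.

\begin{lemma}\label{step}
Given $E_*\in(0,1)$, there are $\eta_*\in(0,1/2)$, $s\in(0,r_0]$ and $\kappa_3>0$ with the following property. Let $u$ solve \eqref{reg} in $Q_2$, with $\e+|\nabla u(0)|\leq\kappa_3$ and
\begin{align}\label{normal}
|\nabla u|\leq1/2,\qquad|u_t|\leq\delta\quad\text{in }Q_2.
\end{align}
Then either $u$ is $(\pm\delta,E_*/2)$-flat for one choice of sign, or $u_{s,m}$ satisfies \eqref{normal}, where $m=((1-\eta_*)s)^\beta$.
\end{lemma}

\begin{proof}
Suppose that $u$ is flat for neither sign. Since $u_t\leq\delta$,
\begin{align*}
0\leq u(x,t)-u(x,0)-\delta t\leq g(x):=\int_{-1}^0(\delta-u_t(x,\tau))\,d\tau\quad\text{in }Q_1.
\end{align*}
The function $g=\delta-u(\cdot,0)+u(\cdot,-1)$ is $1$-Lipschitz and exceeds $E_*/2$ somewhere in $B_1$. Thus $\iint_{Q_1}(\delta-u_t)\geq E_*^{n+1}/C$. Because $0\leq\delta-u_t\leq2\delta$, there is $\nu\in(0,1/2)$, depending only on $n,p,E_*$, such that
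\begin{align*}
|\{u_t\leq(1-\nu)\delta\}\cap Q_1|\geq\nu.
\end{align*}

The function
\begin{align*}
z=\frac{u_t-(1-\nu)\delta}{\nu\delta}\leq1
\end{align*}
is a subsolution for the coefficients \eqref{coef}. On $\{z>0\}$ we have $u_t\geq\delta/2$, so Lemma \ref{weight} yields \eqref{morrey} with a universal constant. By Theorem \ref{growth}, $u_t\leq(1-\nu\eta)\delta$ in $Q_\eta$. The same argument applies to $-u$. With $\eta_*=\nu\eta$ we obtain
\begin{align*}
|u_t|\leq(1-\eta_*)\delta\quad\text{in }Q_\eta.
\end{align*}

Choose $s\leq r_0$ so that $\cC=B_{2s}\times(-8s^{p'},0]$ lies in $Q_\eta$. By compactness and Lemma \ref{decay}, $|\nabla u|\leq s^\beta/4$ in $\cC$ if $\kappa_3$ is small. Finally,
\begin{align*}
m\geq s^\beta/2,\qquad T(s,m)\leq2s^{p'},\qquad\Theta(s,m)=1-\eta_*.
\end{align*}
Hence $Q_2$ corresponds to a subset of $\cC$, and $u_{s,m}$ satisfies \eqref{normal}.
\end{proof}

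\begin{proof}[Proof of Theorem \ref{alt}]
Consider first a solution $u$ with $f=0$, $|\nabla u|\leq1$ and $\nabla u(0)=0$, and its approximations $u^\e$. By Corollary \ref{bounded}, for small $\e$ we have $|\nabla u^\e|\leq2$ and $|u^\e_t|\leq C_2$ in $Q_{1/4}$, with $C_2$ universal. Fix $r_*\leq\min(r_1,1/8)$ with $4^{1-p}r_*C_2\leq\delta$. Then $(u^\e)_{r_*,4}$ satisfies \eqref{normal}.

Take $\eta_*,s,m$ from Lemma \ref{step}. For the pair $(r_*s^j,4m^j)$ the value of $\Theta$ is $4^{p-1}r_*^{-1}(1-\eta_*)^j$. Let $N$ be the first index for which this is at most $1/2$, and set
\begin{align*}
\cF=\{(r_*s^j,4m^j):0\leq j\leq N\}.
\end{align*}
This set does not depend on $u$, and it satisfies \eqref{pairs}.

Since $\e+|\nabla u^\e(0)|\to0$, for small $\e$ we may apply Lemma \ref{step} up to $N$ times in succession. We reach a pair in $\cF$ for which the rescaling of $u^\e$ satisfies \eqref{normal}, and either $j=N$ or this rescaling is $(\pm\delta,E_*/2)$-flat. Along a subsequence the pair and the sign are constant. Letting $\e\to0$, we get the conclusion for $u$, with the stronger bounds $|\nabla u_{r,\mu}|\leq1/2$ and $E_*/2$.

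If no $\kappa_2$ worked, a sequence of counterexamples with $\kappa_2\to0$ would converge, after subtracting constants and passing to a subsequence, to a solution of the kind just considered. The stronger bounds for the limit would give the conclusion for the late terms of the sequence, a contradiction.
\end{proof}

\section{$C^{1,\sigma}$ estimates}\label{final}

We now iterate at an arbitrary point. Theorem \ref{alt} is used until the solution becomes flat, and Theorem \ref{improve} from then on. The process stops if the rescaled gradient at the point ceases to be small, because the equation is then uniformly parabolic nearby.

\begin{theorem}\label{main}
Let $n\geq2$, $p>2$ and $\gamma\in(0,1)$. There is $\sigma\in(0,1)$, depending only on $n,p,\gamma$, with the following property. If $u$ is a weak solution of $u_t-\Delta_pu=f$ in $Q_1$ and
\begin{align*}
\|u\|_{L^\infty(Q_1)}+\|f\|_{C^\gamma(Q_1)}\leq M,
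\end{align*}
then $u$ is continuously differentiable in $(x,t)$ in $Q_{1/2}$, and
\begin{align*}
\|u_t\|_{C^\sigma(Q_{1/2})}+\|\nabla u\|_{C^\sigma(Q_{1/2})}\leq C(n,p,\gamma,M).
\end{align*}
\end{theorem}

\begin{proof}
By Theorem \ref{grad}, only $u_t$ has to be considered. Let $r_1=8^{-1/\gamma}$, and take $C_1,\rho,\kappa_1$ from Theorem \ref{improve}. Let $E_*=\min(\kappa_1,\delta/(4C_1))$, and take $\kappa_2,\cF$ from Theorem \ref{alt}. Put $\kappa=\min(\kappa_1,\kappa_2)$.

\emph{Step 1: the iteration.} Fix a point of $Q_{3/4}$ and translate it to the origin. Subtracting $f(0)t$ from $u$, we may assume that $f(0)=0$. Let $u_0=u_{r,\mu}$, where $\mu\geq1$ is the bound for $|\nabla u|$ given by Theorem \ref{grad} and $r$ is small. Both can be chosen depending only on $n,p,\gamma,M$ so that the following holds for $j=0$:
\begin{align}\label{induct}
\begin{gathered}
\partial_tu_j-\Delta_pu_j=f_j,\qquad|\nabla u_j|\leq1\quad\text{in }Q_1,\\
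f_j(0)=0,\qquad[f_j]_{C^\gamma(Q_1)}\leq2^{-j-1}\kappa E_*.
\end{gathered}
\end{align}
In particular $|f_j|\leq2^{-j}\kappa E_*$.

Suppose that $u_j$ has been defined. If $|\nabla u_j(0)|>\kappa$, we stop and set $J=j$. Otherwise $u_{j+1}$ is a rescaling of $u_j$, chosen as follows. At first we use the pair given by Theorem \ref{alt}, and we keep doing so while (i) holds. If (i) fails for the first time in the step producing $u_k$, then $u_k$ is $(c_k,E_*)$-flat with $|c_k|=\delta$. From then on we use the pair $(\rho,\rho^\beta)$. We allow $J=\infty$, and we put $k=\infty$ if (i) never fails.

All these pairs satisfy \eqref{pairs}. Hence
\begin{align*}
[f_{j+1}]_{C^\gamma(Q_1)}\leq4r_1^\gamma[f_j]_{C^\gamma(Q_1)}=\tfrac12[f_j]_{C^\gamma(Q_1)}.
\end{align*}
For $j\geq k$ let $E_j=2^{k-j}E_*$, so that $|f_j|\leq\kappa E_j$. By induction, Theorem \ref{improve} applies at each step with $k\leq j<J$. Indeed, it shows that $u_j$ is $(c_j,E_j)$-flat with
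\begin{align*}
|c_j-c_k|\leq2C_1E_*\leq\delta/2.
\end{align*}
So \eqref{induct} holds throughout. For $j<k$ let $E_j=C_*$. By \eqref{half}, $u_j$ is then $(0,E_j)$-flat.

Let $T_j$ and $\Theta_j$ belong to the scaling that takes $u_0$ to $u_j$. We have $\Theta_j\leq2^{-j}$ for $j<k$, and $\Theta_j=\Theta_k\leq C2^{-k}$ for $j\geq k$, because $\cF$ is finite. Therefore
\begin{align}\label{rates}
\Theta_j\leq C,\qquad\Theta_jE_j\leq C2^{-j},\qquad\tau\leq T_{j+1}/T_j\leq r_1,
\end{align}
where $C$ and $\tau>0$ depend only on $n,p,\gamma$. Define $\sigma_1$ by $\tau^{\sigma_1}=1/2$. Then $2^{-j}\leq T_j^{\sigma_1}$.

\emph{Step 2: second differences in time.} For $0<h<1/2$ let
\begin{align*}
S_j(h)=|u_j(0,0)-2u_j(0,-h)+u_j(0,-2h)|.
\end{align*}
Flatness gives $S_j\leq3E_j$. Scaling gives $S_0(h)=\Theta_jT_jS_j(h/T_j)$ for $2h<T_j$. If $T_{j+1}\leq2h<T_j$ for some $j<J$, then by \eqref{rates}
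\begin{align*}
S_0(h)\leq C2^{-j}T_j\leq Ch^{1+\sigma_1}.
\end{align*}
This covers every $h$ when $J=\infty$.

Suppose now that $J<\infty$ and $h=T_Js$ with $s<1/2$. By Theorem \ref{grad}, $|\nabla u_J|\geq\kappa/2$ in a cylinder $Q_r$ with $r=r(n,p,\gamma)$. There the equation is uniformly parabolic and can be written as
\begin{align*}
\partial_tu_J-\operatorname{tr}\big(DA_0(\nabla u_J)D^2u_J\big)=f_J,
\end{align*}
with H\"older continuous coefficients and right hand side. The classical Schauder theory \cite{LSU} gives $S_J(s)\leq Cs^{1+\gamma_1}$ for small $s$, where $\gamma_1=\min(\alpha,\gamma)/2$. As $S_J$ is bounded, this holds for all $s<1/2$.

We interpolate this bound with $S_J\leq3E_J$. For $\theta=\gamma_1/(2+2\gamma_1)$ we get $S_J(s)\leq CE_J^\theta s^{1+\gamma_1/2}$. By \eqref{rates}, $\Theta_JE_J^\theta\leq C2^{-J\theta}\leq CT_J^{\theta\sigma_1}$. Hence
\begin{align*}
S_0(h)\leq CT_J^{1+\theta\sigma_1}s^{1+\gamma_1/2}\leq Ch^{1+\sigma_2},\qquad\sigma_2=\min(\theta\sigma_1,\gamma_1/2).
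\end{align*}
Thus $S_0(h)\leq Ch^{1+\sigma_2}$ in all cases.

\emph{Step 3: conclusion.} Subtracting a linear function of $t$ does not change second differences. Returning to the original solution, we have proved that
\begin{align*}
|u(x,t)-2u(x,t-h)+u(x,t-2h)|\leq Ch^{1+\sigma_2}
\end{align*}
for all $(x,t)\in Q_{3/4}$ and $h\leq h_0$, where $C$ and $h_0$ depend only on $n,p,\gamma,M$. Since $0<\sigma_2<1$ and $u$ is continuous and bounded, the characterization of H\"older spaces by second differences gives
\begin{align*}
\|u(x,\cdot)\|_{C^{1,\sigma_2}([-1/2,0])}\leq C\quad\text{for every }x\in B_{3/4}.
\end{align*}
For $(x,t),(y,t)\in Q_{1/2}$ and $h\leq1/4$, we compare $u_t$ with the backward difference quotient and use the bound for $\nabla u$:
\begin{align*}
|u_t(x,t)-u_t(y,t)|\leq Ch^{\sigma_2}+C|x-y|/h.
\end{align*}
The choice $h=|x-y|^{1/(1+\sigma_2)}/4$ proves the theorem with $\sigma=\sigma_2/(1+\sigma_2)$.
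\end{proof}

\subsection{Applications}

By Theorem \ref{main}, each time slice solves an elliptic equation with a H\"older source. This gives the optimal regularity in space.

\begin{corollary}
Under the hypotheses of Theorem \ref{main}, for $(x,t),(y,s)\in Q_{1/8}$,
\begin{align*}
|\nabla u(x,t)-\nabla u(y,s)|\leq C\big(|x-y|^{\frac1{p-1}}+|t-s|^{\frac1p}\big).
\end{align*}
Moreover $|\nabla u|^{p-2}\nabla u$ is Lipschitz in $x$ in $Q_{1/8}$, with constant $C=C(n,p,\gamma,M)$.
\end{corollary}

\begin{proof}
For $-1/4<t\leq0$, the function $v=u(\cdot,t)$ solves $\Delta_pv=g$, where $g=(u_t-f)(\cdot,t)$ is bounded in $C^\sigma(B_{1/2})$. Theorem \ref{sharp}(b) gives $[\nabla v]_{C^\beta(B_{1/4})}\leq C$. The estimate in time follows from this and the bound for $u_t$, by Taylor's formula with a step comparable to $|t-s|^{1/p'}$, as in Lemma \ref{decay}.

Let $x_0\in B_{1/8}$ with $\mu=|\nabla v(x_0)|>0$, and let $r=\lambda\mu^{p-1}$. If the constant $\lambda$ is small enough, then $B_r(x_0)\subset B_{1/4}$, and $\tilde v(x)=v(x_0+rx)/(r\mu)$ satisfies
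\begin{align*}
\tfrac12\leq|\nabla\tilde v|\leq\tfrac32,\qquad[\nabla\tilde v]_{C^\beta(B_1)}\leq1,\qquad\Delta_p\tilde v=\lambda g(x_0+rx)\quad\text{in }B_1.
\end{align*}
The elliptic Schauder estimate gives $|D^2\tilde v(0)|\leq C$, that is, $|D^2v(x_0)|\leq C\mu^{2-p}$. The continuous field $|\nabla v|^{p-2}\nabla v$ thus has a bounded derivative wherever it does not vanish, and so it is Lipschitz.
\end{proof}

Since $f$ need not be differentiable, we can also include lower order terms.

\begin{corollary}
Let $H$ be locally H\"older continuous in all its arguments, and let $u$ be a weak solution of
\begin{align*}
u_t-\Delta_pu=H(x,t,u,\nabla u)
\end{align*}
with locally bounded gradient. Then $u_t$ is locally H\"older continuous.
\end{corollary}

\begin{proof}
The right hand side is locally bounded. By Theorem \ref{grad} and \eqref{half}, $u$ and $\nabla u$ are locally H\"older continuous. The right hand side is therefore locally H\"older continuous too, and Theorem \ref{main} applies on small cylinders.
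\end{proof}

\end{document}
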